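# Absence of fractal clustering for heavy particles in rough turbulent flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a cloud of inertial particles carried by one realization of an incompressible Kraichnan flow on the torus, for every dimension $d\ge2$ and every Hölder exponent $h\in(0,1)$. We show that any cloud, even a point mass, immediately acquires a bounded phase-space density. There is a unique, exponentially attractive random equilibrium, and its spatial concentration is almost surely bounded. As the Stokes time $\tau$ tends to zero, the mean square of the concentration stays bounded, and its maximum grows more slowly than any power of $1/\tau$. This proves, for moments of all orders, the prediction that heavy particles form no fractal clusters in rough flows. We also obtain the tracer limit and Richardson's law.

## 1. Introduction

In this paper, we determine how strongly heavy particles can concentrate in a spatially rough random flow. Our object is the whole particle distribution in a given realization of the fluid, for the full range of Hölder exponents $h\in(0,1)$.

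Viscous drag makes the motion of a heavy particle dissipative. In a smooth flow, a cloud of such particles therefore collapses onto a singular set in phase space, and simulations show multifractal clusters in physical space [4]. Turbulent velocities are rough above the Kolmogorov scale, and a different picture is expected there. Balkovsky, Falkovich and Fouxon [2] and Bec, Cencini and Hillerbrand [5] predicted that particles in a rough flow distribute inhomogeneously but form no fractal clusters. We prove this for the white-in-time flow used in [5].

### 1.1. The equations

Let $d\ge2$ and $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$. The fluid velocity is the time derivative of a Brownian vector field $W(t,x)$ with spatial covariance
$$
\mathcal C(r)=\sum_{p\in\mathbb Z^d\setminus\{0\}}\widehat{\mathcal C}(p)e^{ip\cdot r},\qquad \widehat{\mathcal C}(p)=\frac{c_0}{|p|^{d+2h}}\Big(I-\frac{p\otimes p}{|p|^2}\Big).
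$$
We choose $c_0$ so that $Q(r):=\mathcal C(0)-\mathcal C(r)$ is asymptotic at $r=0$ to the Kraichnan tensor
$$
Q_0(r)=|r|^{2h}\Big[(d-1+2h)I-2h\frac{r\otimes r}{|r|^2}\Big].
$$
Other intensities reduce to this one by a change of time.

For a particle with position $X$ and Stokes time $\tau>0$, put $U=\tau\dot X$. Then $Z=(X,U)$ solves
$$
dX_t=\tau^{-1}U_t\,dt,\qquad dU_t=-\tau^{-1}U_t\,dt+W(dt,X_t).\tag{1.1}
$$
The difference $\Delta=(R,V)$ of two particles in the same flow satisfies
$$
dR_t=\tau^{-1}V_t\,dt,\qquad dV_t=-\tau^{-1}V_t\,dt+dM_t,\qquad d\langle M\rangle_t=2Q(R_t)\,dt,\tag{1.2}
$$
where $M$ is a martingale. Throughout, we set
$$
\alpha=2-2h,\qquad \nu=\frac{d(2+h)}{1-h},\qquad \ell=\tau^{1/\alpha}.
$$
The *Stokes length* $\ell$ is the size of the eddies with turnover time $\tau$.

### 1.2. History and results

For smooth flows, ergodicity of the reduced pair dynamics was proved in [13] and sharpened in [1, 17]. Herzog and Nguyen [18] treated rough flows. They studied the planar pair equation with a reflecting boundary and proved geometric ergodicity, together with moment bounds for the rescaled relative velocity, when $h$ is small.

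These results concern two particles, averaged over the fluid. Fractal clustering is a property of the whole cloud in a given fluid, and its dimension of order $N$ involves $N$ particles. To our knowledge, no bound on the concentration in a rough flow was previously available. A wall imposed on the separation of a pair does not define the motion of a cloud, so we use a periodic box.

Our main result, Theorem 2.2, shows that the equilibrium concentration $n^*$ is a bounded function and that, for all $q<\infty$ and $\varepsilon>0$,
$$
\mathbf E\|n^*\|_2^2\le C,\qquad \mathbf E\|n^*\|_\infty^q\le C(q,\varepsilon)\,\tau^{-\varepsilon},\qquad 0<\tau\le1 .
$$
Boundedness excludes fractal clusters and singular caustics below the Stokes length. The dependence on $\tau$ excludes fractal scaling between $\ell$ and the box size, however long this range is.

The mechanism is that inertial particles are spontaneously stochastic (Theorem 2.4). We also prove that they converge to tracers as $\tau\to0$, and we derive their Richardson law (Theorem 2.5). The form of this law was found numerically in [6, (23)], where a direct derivation is noted as missing.

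### 1.3. Remarks on flows of kernels

Tracers released at one point of a rough Kraichnan flow separate [7]. Le Jan and Raimond [19] described them by a flow of random Markov kernels, constructed through Wiener chaos. We use their construction for (1.1).

For tracers, multi-point heat kernel bounds are due to Hakulinen [16], and anomalous dissipation and regularization are studied in [11, 21]. The closest work is that of Drivas, Galeati and Pappalettera [9], who proved that transported scalars become bounded and established Richardson's law for tracers; see also [12]. Inertia adds two difficulties. The noise acts only on the velocity, and the dynamics contracts volume, so the equilibrium is random and not explicit.

We represent second moments by a jump process in Fourier space whose explosion measures dissipation. This idea appears for a shell model in [3]. The frictionless version of our Fourier equation appears in the plasma physics paper [20]. We combine it with the iterations of Nash and De Giorgi and, as in [18], with Lyapunov functions and minorization.

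Non-uniqueness from the origin for a scalar frictionless analogue of (1.2) was proved in [14]. For small-mass limits with smooth coefficients, see [8] and its references.

### 1.4. Organization of paper

Section 2 states the results, and Section 3 explains the scalings behind them. Section 4 constructs the flow and its dual. Sections 5 and 6 prove the density bounds, and Section 7 constructs the equilibrium. Section 8 gives Lyapunov bounds uniform in $\tau$, which are used in Section 9 to finish the proofs. The appendix contains two auxiliary arguments.

## 2. Notation, Mathematical Setting and Main Results

Let $\mathcal O=\mathbb T^d\times\mathbb R^d$. On a torus, $|r|$ is the distance to the origin. Write $W(t,x)=\sum_j\sigma_j(x)B^j_t$, where the $B^j$ are independent two-sided Brownian motions and each $\sigma_j$ is a real divergence-free Fourier mode. A *particle* is a weak solution of (1.1), adapted to a filtration for which the $B^j$ are Brownian motions.

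We write $\|\cdot\|_p$ for Lebesgue norms and $[F]_q=(\mathbf E|F|^q)^{1/q}$. Measures are identified with their densities, $|\mu|$ is the total mass of a positive measure, and kernels act on measures from the right.

Fix any $\tau_*\ge1$ and assume $\tau\le\tau_*$. The constants $c,C>0$ depend only on $d,h,\tau_*$ and on the parameters indicated.

**Proposition 2.1.** *There are random Markov kernels $K_{s,t}$ on $\mathcal O$, measurable with respect to the increments of $W$ on $[s,t]$, with the following properties.*

(a) *Particles exist from every initial condition $Z_s=z$. For each of them, the conditional law of $Z_t$ given $W$ is $K_{s,t}(z,\cdot)$. For every finite measure $\mu$ and $s\le t\le t'$, almost surely $\mu K_{s,t}K_{t,t'}=\mu K_{s,t'}$.*

(b) *Almost surely, $\mathrm{Leb}\,K_{s,t}\le e^{d(t-s)/\tau}\,\mathrm{Leb}$.*

(c) *Let $K^J$ be the classical flow of (1.1) with $W$ truncated to the modes $|p|\le J$. If the spatial marginal of $\mu$ has no atoms, then $\mu K^J_{s,t}(\varphi)\to\mu K_{s,t}(\varphi)$ in $L^2(\mathbf P)$ as $J\to\infty$, for every $\varphi\in C_b(\mathcal O)$.*

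Thus $K$ is the limit of the ordinary particle dynamics as the Kolmogorov scale tends to zero. No molecular diffusion is added.

Put $K_t=K_{0,t}$. The *cloud* started from a probability measure $\mu$ is $f_t=\mu K_t$, and its *concentration* $n_t$ is its spatial marginal. An *equilibrium* is a family $(f^*_t)_{t\in\mathbb R}$ of identically distributed random probability measures, adapted to the past increments of $W$, such that $f^*_sK_{s,t}=f^*_t$.

**Theorem 2.2.** *Let $d\ge2$ and $h\in(0,1)$.*

(a) *There is a unique equilibrium. There is $\gamma(\tau)>0$ such that every cloud satisfies*
$$
\mathbf E\|f_t-f^*_t\|_\infty\le C(\tau)\,e^{-\gamma t}\big(1+\mu(|u|^2)\big),\qquad t\ge2\tau .
$$

(b) *The measure $f^*=f^*_0$ and its concentration $n^*$ have bounded densities. For all $q\ge1$,*
$$
\big[\|f^*\|_\infty\big]_q\le Cq^{\nu}\ell^{-2d},\qquad \big[\|n^*\|_\infty\big]_q\le Cq^{6\nu}\ell^{-d}.
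$$
*The concentration is inhomogeneous: $\mathbf E|\widehat{n^*}(k)|^2>0$ for every $k\in\mathbb Z^d$.*

(c) *For all $q\ge1$ and $\varepsilon>0$,*
$$
\mathbf E\|n^*\|_2^2\le C,\qquad \big[\|n^*\|_\infty\big]_q\le C(q,\varepsilon)\,\tau^{-\varepsilon}.
$$

**Remark 2.3.** The dimension $\mathcal D_q$ of order $q>1$ is defined by the scaling
$$
S_q(r):=\int n^*(B(x,r))^{q-1}\,n^*(dx)\approx r^{(q-1)\mathcal D_q}.
$$
For every $r\le1$,
$$
c(q)\,r^{d(q-1)}\le S_q(r)\le C(q)\,\|n^*\|_\infty^{q-1}\,r^{d(q-1)},
$$
where the lower bound is Hölder's inequality on a partition into cubes. Hence $\mathcal D_q=d$ almost surely for all $q>1$. Part (c) also gives $\mathbf ES_2(r)\asymp r^d$, uniformly in $r$ and $\tau$.

In a smooth flow, by contrast, no equilibrium has a phase-space density. The identity $f_t(Z_t)=e^{dt/\tau}f_0(Z_0)$ would contradict stationarity.

**Theorem 2.4.** *For every cloud, every $t>0$ and every $q\ge1$,*
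$$
\big[\|f_t\|_\infty\big]_q\le Cq^\nu\ell^{-2d}\max(1,\tau/t)^\nu .
$$
*In particular, (1.1) has no strong solution. If $\mu$ is a point mass and $t\le\tau$, then $\mathbf E\|f_t\|_\infty\ge c\,\ell^{-2d}(\tau/t)^\nu$, and the separation of two independent samples from $f_t$ satisfies*
$$
\mathbf E|R_t|^2\asymp\ell^2(t/\tau)^{3/(1-h)}.
$$

For $h=5/6$, this is the law $|R_t|\sim t^9$ that Fouxon and Horvai [10] obtained by dimensional analysis of a white-noise model.

Let $K^0$ be the Le Jan–Raimond flow of the tracer equation $dX_t=W(dt,X_t)$.

**Theorem 2.5.** (a) *Let $\tau\to0$ and $u_\tau\to0$. For all $t>0$, $x\in\mathbb T^d$ and $\varphi\in C(\mathbb T^d)$, we have $K_t\varphi(x,u_\tau)\to K^0_t\varphi(x)$ in $L^2(\mathbf P)$.*

(b) *Let $t\to0$ and $\tau/t\to0$. Consider two particles, independent given $W$, with $|\Delta_0|=O(\ell)$. Then $t^{-1/\alpha}|R_t|$ converges in law. The limit has density proportional to*
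$$
s^{d-1}\exp\Big(-\frac{s^\alpha}{(d-1)\alpha^2}\Big),\qquad s>0 .
$$

**Remark 2.6.** We do not determine the exact growth of $\|n^*\|_\infty$ as $\tau\to0$. We also do not prove the further prediction of [5] that the pair statistics collapse onto a single function of $r/\ell$.

## 3. Heuristics

Take $\tau=\ell=1$. At separations $|r|\ll1$, transport and noise in (1.2) balance when $|v|\sim|r|^{(1+2h)/3}$, on the time scale $|r|^{\alpha/3}$. This is the regime that forces $h$ to be small in [18].

The time scales are summable over dyadic separations. A point should therefore spread in time $t$ over a phase-space volume $t^{3d/\alpha}\,t^{d(1+2h)/\alpha}=t^\nu$. Friction contracts volume only at the fixed rate $d$, so spreading wins at small scales. We prove this by an energy estimate, which needs no Lyapunov function in this regime.

The energy estimate controls only second moments. However, the flow can raise the $L^p$ norms of a cloud by at most a bounded factor in unit time. One episode of spreading is thus enough, and each short time interval offers a new chance of one. This gives all moments and then boundedness.

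At separations $|r|\gg1$, the martingale $Y=R+V$ is close to $R$ and moves almost like the separation of two tracers. Tracers preserve volume, so the concentration should grow very little from one large scale to the next.

## 4. The Flow and Its Dual Process

For $\eta=(k,\xi)\in\mathbb Z^d\times\mathbb R^d$, put $e_\eta(x,u)=e^{i(k\cdot x+\xi\cdot u)}$.

*Proof of Proposition 2.1 (a), (b).* Take $s=0$. The solutions $Z^J$ of the truncated equations are tight jointly with $W$. The map $x\mapsto(\sigma_j(x))_j$ is continuous into the square-summable sequences, with uniformly small tails. Hence every limit is a particle.

For any particle, $\int W(dt,X_t)$ is a Brownian motion with covariance $\mathcal C(0)$. Thus $Z$ is Markov, with semigroup
$$
T_te_{(k,\xi)}=\exp\Big(-\frac12\int_0^t\xi(s)\cdot\mathcal C(0)\xi(s)\,ds\Big)e_{(k,\xi(t))},\qquad \tau\dot\xi=k-\xi,\quad \xi(0)=\xi .\tag{4.1}
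$$
The span of the $e_\eta$ is preserved by $T_t$ and by $A_j=\sigma_j\cdot\nabla_u$. For $\varphi$ in this span, Itô's formula gives
$$
\varphi(Z_t)=T_t\varphi(z)+\sum_j\int_0^tA_jT_{t-s}\varphi(Z_s)\,dB^j_s .
$$
Iterate this identity. The remainder after $n$ iterations is an $(n+1)$-fold Itô integral, so it is orthogonal to the Wiener chaoses of order at most $n$. Therefore
$$
\mathbf E[\varphi(Z_t)\mid W]=\sum_{n\ge0}\sum_{j_1,\dots,j_n}\int_{0<s_1<\dots<s_n<t}T_{s_1}A_{j_1}T_{s_2-s_1}\cdots A_{j_n}T_{t-s_n}\varphi(z)\,dB^{j_1}_{s_1}\cdots dB^{j_n}_{s_n}.\tag{4.2}
$$
The right side does not depend on the particle, and it defines $K_t$. By (4.3) below it is continuous in $z$ with values in $L^2(\mathbf P)$, so $K_t$ has a jointly measurable version.

The same computation from time $s$, conditionally on the past $\mathcal F_s$, gives $\mathbf E[\varphi(Z_t)\mid\mathcal F_s,W]=K_{s,t}\varphi(Z_s)$. This yields the flow property.

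Uniqueness of the conditional law also shows that $K^J_t\varphi(z)\to K_t\varphi(z)$ weakly in $L^2(\mathbf P)$ for $\varphi\in C_b$. The truncated flow has Jacobian $e^{-dt/\tau}$. Hence $\int fK^J_t\varphi\le e^{dt/\tau}\int\varphi$ for nonnegative $f,\varphi\in C_c$ with $f\le1$. This inequality passes to weak limits and gives (b). $\square$

Part (c) is proved in the appendix and is not used elsewhere.

Several particles will always be taken independent given $W$. By the Yamada–Watanabe construction, they are particles for a common filtration. By the flow property, $N$ of them form a Markov process with semigroup $\mathbf EK_t^{\otimes N}$.

The **dual process** $\eta_t=(k_t,\xi_t)$ follows $\tau\dot\xi=k-\xi$, while $k$ jumps to $k+p$ at rate $\xi\cdot\widehat{\mathcal C}(p)\xi$. Let $\zeta_J$ be its exit time from $\{|k|\le J\}$. The jump rates are bounded before $\zeta_J$, so $\zeta=\lim_J\zeta_J$ is its explosion time.

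**Lemma 4.1.** *For all $\eta$, $t$, $z$ and $z'$,*
$$
\mathbf E\big[K_te_\eta(z)\overline{K_te_\eta(z')}\big]=\mathbf E_\eta\big[e_{\eta_t}(z-z');\,t<\zeta\big].\tag{4.3}
$$

*Proof.* Apply the Itô isometry to (4.2). On the function $e_\eta(z-z')$, the operator $T_t\otimes T_t$ moves $\xi$ as in (4.1) and multiplies by $\exp(-\int_0^t\xi\cdot\mathcal C(0)\xi)$. This factor is the probability of no jump. Moreover,
$$
\sum_j(A_j\otimes A_j)\,e_\eta(z-z')=\sum_p\xi\cdot\widehat{\mathcal C}(p)\xi\;e_{(k+p,\xi)}(z-z').
$$
The $n$-th chaos thus gives the contribution of the paths with exactly $n$ jumps. $\square$

It follows that the difference $\Delta$ of two particles is Markov. Its semigroup $P_t$ satisfies $P_te_\eta(z)=\mathbf E_\eta[e_{\eta_t}(z);t<\zeta]$.

The same arguments apply to tracers, with $A_j=\sigma_j\cdot\nabla_x$. They give $\mathrm{Leb}\,K^0_t\le\mathrm{Leb}$, and (4.3) holds for the chain on $\mathbb Z^d$ with rates $k\cdot\widehat{\mathcal C}(p)k$. We denote the law of this chain by $\mathbf P^0_k$.

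**Stokes units.** From now on, unless stated otherwise, we measure $x$ and $u$ in units of $\ell$, and time in units of $\tau$. Then $\tau=1$, and the torus has side $2\pi L$ with $L=1/\ell\ge c$. The wave vectors lie in $L^{-1}\mathbb Z^d$, the formula for $\widehat{\mathcal C}$ acquires a factor $L^{-d}$, and $Q$ becomes $Q_L=L^{2h}Q(\cdot/L)$. We usually drop the subscript. By Lemma A.1, $Q$ is smooth off the origin and
$$
\begin{gathered}
c|r|^{2h}I\le Q(r)\le C|r|^{2h}I,\qquad |Q(r)-Q(r')|\le C|r-r'|^h(|r|+|r'|)^h,\\
|Q(r)-Q_0(r)|\le CL^{-\alpha}|r|^2\quad\text{for }|r|\le L .
\end{gathered}\tag{4.4}
$$

## 5. The Two-Particle Density

Write $\int d\eta=L^{-d}\sum_k\int d\xi$ and $\langle k\rangle=(1+|k|^2)^{1/2}$.

**Proposition 5.1.** *For $t\le1$, we have $\int\mathbf P_\eta(\zeta>t)\,d\eta\le Ct^{-\nu}$. Consequently, for every $t>0$, the kernel $P_t$ has a density $g_t(z,z')$, continuous in $(z,z')$, with $g_t\le g_t(0,0)\le C\max(1,t^{-\nu})$. For every finite signed measure $\mu$,*
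$$
\mathbf E\|\mu K_t\|_2^2=\iint g_t(z-z',0)\,\mu(dz)\mu(dz').\tag{5.1}
$$

*Proof.* The consequences follow from (4.3) by Fourier inversion and Plancherel's theorem. We prove the first bound. Put
$$
\mathcal G^\pm=\pm(k-\xi)\cdot\nabla_\xi+\mathcal J,\qquad \mathcal Ja(k,\xi)=\sum_p\xi\cdot\widehat{\mathcal C}(p)\xi\,\big(a(k+p,\xi)-a(k,\xi)\big).
$$
Let $S^\pm_t$ be the corresponding semigroups, killed outside $\{|k|\le J\}$. All constants below are independent of $J$. Since $\mathcal J$ is symmetric, the adjoint of $S^+_t$ is $e^{dt}S^-_t$. Thus
$$
\int\mathbf P_\eta(\zeta_J>t)\,d\eta\le e^{dt/2}\|S^+_{t/2}1\|_2\,\|S^-_{t/2}1\|_2 .
$$
By monotone convergence, it suffices to prove $\|a_t\|_2^2\le Ct^{-\nu}$ for $a_t=S^\pm_ta_0$, where $0\le a_0\le1$ is smooth with compact support in $\{|k|\le J\}$. Such an $a_t$ solves a finite first-order system. It is smooth and compactly supported, and $0\le a_t\le1$.

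*Step 1: damping.* Extend $a$ by zero to $|k|>J$. Then
$$
\partial_ta^2=\mathcal G^\pm(a^2)-\Gamma,\qquad \Gamma=\sum_p\xi\cdot\widehat{\mathcal C}(p)\xi\,\big(a(k+p,\xi)-a(k,\xi)\big)^2.\tag{5.2}
$$
Integration shows that $e^{-dt}\|a_t\|_2^2$ is nonincreasing and that $\int_0^1\!\int\Gamma\le C\|a_0\|_2^2$.

Since $h<d/2$, Hardy's inequality gives $\||r|^{-h}\varphi\|_2\le C\|\varphi\|_{H^h}$ on the torus. By scaling, its constant is uniform in $L$. Its dual form is $\|\varphi\|_{H^{-h}}\le C\||r|^h\varphi\|_2$. Let $\check a(r,\xi)$ be the inverse Fourier transform of $a$ in $k$. Then Plancherel's theorem and (4.4) give
$$
\int\Gamma\,d\eta=2(2\pi)^d\iint\xi\cdot Q(r)\xi\,|\check a|^2\,dr\,d\xi\ge c\int|\xi|^2\langle k\rangle^{-2h}a^2\,d\eta .\tag{5.3}
$$

*Step 2: transport.* The bound (5.3) is weak when $\xi$ is small. To cover that region, set
$$
\lambda=\langle k\rangle^{(1+2h)/3},\qquad \Lambda=(\lambda^2+|\xi|^2)^{1/2},\qquad b=\frac{k\cdot\xi}{\langle k\rangle\Lambda}.
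$$
Direct differentiation gives $|b|\le1$, $|\xi\cdot\nabla_\xi b|\le1$, $|\nabla_k^2b|\le C\langle k\rangle^{-2}$ and
$$
k\cdot\nabla_\xi b\ge\frac{|k|^2\lambda^2}{\langle k\rangle\Lambda^3}\ge0 .
$$
When $|k|\ge1$ and $|\xi|\le\lambda$, this lower bound is at least $c\langle k\rangle/\lambda=c\lambda^2\langle k\rangle^{-2h}$. Pairing $p$ with $-p$, we also find
$$
|\mathcal Jb|\le C|\xi|^2L^{-d}\sum_p|p|^{-d-2h}\min\big(1,|p|^2\langle k\rangle^{-2}\big)\le C|\xi|^2\langle k\rangle^{-2h}.
$$
By (5.2),
$$
\frac d{dt}\int ba^2=\int\big[\mp k\cdot\nabla_\xi b\pm(\xi\cdot\nabla_\xi b+d\,b)+\mathcal Jb\big]a^2-\int b\,\Gamma .
$$
Step 1 controls the time integral of every term except the one containing $k\cdot\nabla_\xi b$. It therefore controls that term as well. Adding (5.3), we obtain
$$
\int_0^1\!\!\int w\,a_t^2\,d\eta\,dt\le C\|a_0\|_2^2,\qquad w=\Lambda^2\langle k\rangle^{-2h}.\tag{5.4}
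$$

*Step 3: iteration.* If $w\le\theta$ with $\theta\ge1$, then $\langle k\rangle\le\theta^{3/\alpha}$ and $|\xi|\le\theta^{(1+2h)/\alpha}$. Hence $\{w\le\theta\}$ has measure at most $C\theta^\nu$. Split $\int_0^t\|a_s\|_2^2\,ds$ at $w=A/t$, using $a\le1$ on one part and (5.4) on the other. For $t\le1$, this gives
$$
e^{-d}\,t\,\|a_t\|_2^2\le Ct(A/t)^\nu+C(t/A)\|a_0\|_2^2 .
$$
For a large fixed $A$, it follows that $\|a_t\|_2^2\le Ct^{-\nu}+2^{-\nu-1}\|a_0\|_2^2$. Apply this on each interval $[2^{-j-1}t,2^{-j}t]$ and sum the geometric series. The result is $\|a_t\|_2^2\le Ct^{-\nu}$. $\square$

**Remark 5.2.** For tracers on the original torus, Proposition 5.1 holds with $d/\alpha$ in place of $\nu$. Indeed, $\widehat{\mathcal C}(p)p=0$, so the dual chain is symmetric and
$$
\sum_k\Gamma=\sum_{k,p}\big|\widehat{\mathcal C}(p)^{1/2}\big((k+p)a(k+p)-ka(k)\big)\big|^2\ge c\sum_k|k|^2\langle k\rangle^{-2h}a(k)^2,
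$$
as in (5.3). Thus (5.4) holds with $w=\langle k\rangle^\alpha$, and Step 3 applies.

## 6. From Two Particles to the Cloud

The kernel $K_{s,t}$ is independent of the past. Estimates proved for a deterministic measure therefore apply conditionally to any random measure known at time $s$. We use this without further comment.

**Proposition 6.1.** *For a finite positive measure $\mu$, $t\le1$ and $q\ge1$,*
$$
\big[\|\mu K_t\|_\infty\big]_q\le Cq^\nu t^{-\nu}|\mu| .
$$
*The same holds for $K^0$ on the original torus, with $d/\alpha$ in place of $\nu$.*

*Proof.* We first show that, for every integer $i\ge1$,
$$
\mathbf P\big(\|\mu K_t\|_2^2>C(i/t)^\nu|\mu|^2\big)\le e^{-i}.\tag{6.1}
$$
Divide $[0,t]$ into $i$ equal intervals. By (5.1) and Markov's inequality, the squared norm at the end of each interval exceeds $C_0(i/t)^\nu|\mu|^2$ with conditional probability at most $1/e$, for a suitable $C_0$. By Proposition 2.1(b) and interpolation, the squared norm can grow by at most a factor $e^d$ in the remaining time. This proves (6.1) with $C=e^dC_0$.

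Now assume $|\mu|=1$. For a number $M$ to be chosen, set
$$
t_j=t(1-2^{-j}),\qquad M_j=M(1-2^{-j})e^{dt_j},\qquad \mu_0=\mu,\qquad \mu_j=(f_{t_j}-M_j)_+\quad(j\ge1).
$$
Since $f_{t_j}\le\mu_j+M_j$, Proposition 2.1(b) gives
$$
\mu_{j+1}\le\big(\mu_jK_{t_j,t_{j+1}}-2^{-j-1}M\big)_+,\qquad\text{so}\qquad |\mu_{j+1}|\le\frac{2^{j+1}}M\|\mu_jK_{t_j,t_{j+1}}\|_2^2 .
$$
Apply (6.1) on $[t_j,t_{j+1}]$ with $2^ji$ in place of $i$, and put $b=2^{2\nu+1}$. Outside an event of probability at most $\sum_je^{-2^ji}\le2e^{-i}$,
$$
|\mu_{j+1}|\le C_1(i/t)^\nu M^{-1}b^j|\mu_j|^2\qquad\text{for all }j .
$$
Choose $M=C_1b\,(i/t)^\nu$. Induction gives $|\mu_j|\le b^{-j}$. Since $f_t\le\mu_jK_{t_j,t}+e^dM$ for every $j$, we conclude that $f_t\le e^dM$ outside the exceptional event. Integrating this tail bound proves the claim. For tracers, use Remark 5.2. $\square$

*Proof of Theorem 2.4.* The upper bound is Proposition 6.1, applied on the last unit interval when $t>1$. A strong solution would make $K_t(z,\cdot)$ a point mass.

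Let $\Delta_0=0$ and $t\le1$, and put $E_t=\sup_{s\le t}\mathbf E|V_s|^2$. Equation (1.2) gives $\mathbf E|R_t|^2\le t^2E_t$ and $E_t\le Ct(t^2E_t)^h$. Hence
$$
\mathbf E|V_t|^2\le Ct^{2(1+2h)/\alpha},\qquad \mathbf E|R_t|^2\le Ct^{6/\alpha}.
$$
Thus $\Delta_t$ lies in a set of volume $Ct^\nu$ with probability at least $1/2$. It follows that
$$
\mathbf E\|f_t\|_\infty\ge\mathbf E\|f_t\|_2^2=g_t(0,0)\ge ct^{-\nu}.
$$
Finally, the bound on $V_t$ and $g_t\le Ct^{-\nu}$ give $\mathbf P(|R_t|\le\theta t^{3/\alpha})\le\frac14+C\theta^d$. Taking $\theta$ small gives the lower bound on $\mathbf E|R_t|^2$. $\square$

To integrate over velocities, we need decay away from a reference particle. We use the coordinates $(y,v)$ for the pair, where $y=r+v$. Its generator is then
$$
\mathcal L=-v\cdot\nabla_v+Q(y-v):\partial^2,\qquad \partial=\nabla_y+\nabla_v .
$$
Fix a function $\rho_1$ on the original torus that is smooth off the origin, equals $|y|$ for $|y|\le1$, and is at least $1$ elsewhere. Put
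$$
\rho(y)=L\rho_1(y/L),\qquad \Theta=(1+\rho(y)^2+|v|^2)^{1/2}.
$$
Then $\rho\asymp|y|$, $\Theta\asymp1+|r|+|v|$ and $|Q(r)|\le C\Theta^{2h}$. Also $|\partial^j\Theta|\le C\Theta^{1-j}$ for $j=1,2$.

**Lemma 6.2.** *Suppose that $H\in C^2$ satisfies $\mathcal LH\le B$ and $\partial H\cdot Q\,\partial H\le B$. Let $Z'$ be a particle started at $z'$. For $a\ge0$, put $E=\{w:H(w-Z'_1)\ge H(z-z')+a\}$. Then*
$$
\big[\|1_E\,K_1(z,\cdot)\|_\infty\big]_q\le C(B)\,q^{4\nu}e^{-a/q}.
$$

*Proof.* Let $Z$ start at $z$, and put $\Phi_t=H(Z_t-Z'_t)-H(z-z')$ and $t_j=1-8^{-j}$. The drift of $\Phi$ is at most $B$, and its quadratic variation grows at rate at most $2B$. With constants depending on $B$, we therefore have $\mathbf Ee^{2\Phi_t}\le C$ for $t\le1$ and
$$
\mathbf P(\Phi_t-\Phi_{t_{j-1}}\ge2^{-j})\le Ce^{-c2^j},\qquad t_{j-1}\le t\le1 .\tag{6.2}
$$
Let $f_t=K_t(z,\cdot)$ and $E_j=\{w:H(w-Z'_{t_j})\ge H(z-z')+a-2^{-j}\}$. Define the mass entering $E_j$ by
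$$
\mu_0=1_{E_0}\delta_z,\qquad \mu_j=1_{E_j}\cdot\big(1_{E_{j-1}^c}f_{t_{j-1}}\big)K_{t_{j-1},t_j}.
$$
For $j\ge1$, the Cauchy–Schwarz inequality gives
$$
\mathbf E|\mu_j|\le e^{1-a}\,\mathbf E\big[e^{\Phi_{t_j}};\,\Phi_{t_j}-\Phi_{t_{j-1}}\ge2^{-j}\big]\le Ce^{-a-c2^j}.
$$
The last bound also holds for $j=0$, since $\mu_0=0$ when $a>1$. By induction on $i$,
$$
1_Ef_1\le\sum_{j\le i}\mu_jK_{t_j,1}+1_E\cdot(1_{E_i^c}f_{t_i})K_{t_i,1}.
$$
The expected mass of the last term tends to zero by (6.2). Since $|\mu_j|\le1$, Proposition 6.1 yields
$$
\big[\|1_Ef_1\|_\infty\big]_q\le Cq^\nu\sum_j8^{j\nu}e^{-(a+c2^j)/q}\le Cq^{4\nu}e^{-a/q}.\qquad\square
$$

**Corollary 6.3.** *Let $\kappa(r)=(1+|r|)^{-d-1}$. For every cloud and all $q,\lambda,M\ge1$,*
$$
\big[\|n_1\|_\infty\big]_q\le Cq^{6\nu},\qquad \big[\|(n_1-\lambda\,\kappa*n_1)_+\|_\infty\big]_q\le C(q,M)\lambda^{-M}.
$$

*Proof.* By convexity, we may take $\mu=\delta_z$. Lemma 6.2 applies to $H=\Theta^{1-h}$ and $z'=z$. Summing over integer values of $a$ shows that
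$$
\mathcal X=\big\|\Theta(\cdot-Z_1')^{2d+1}K_1(z,\cdot)\big\|_\infty
$$
satisfies $[\mathcal X]_q\le Cq^{6\nu}$. Integration in the velocity gives $n_1\le C\mathcal X\,\kappa(\cdot-X'_1)$, which proves the first bound.

The conditional law of $X_1'$ given $W$ is $n_1$. Conditioning on $W$ therefore gives
$$
n_1\le\lambda\,\kappa*n_1+\mathbf E\big[C\mathcal X\,1_{C\mathcal X>\lambda}\mid W\big].
$$
The second bound follows from the moments of $\mathcal X$. $\square$

## 7. Minorization and the Equilibrium

**Lemma 7.1.** *If $|z|,|z_*|\le A$, then $P_2(z,B(z_*,\delta))\ge c(A,\delta)>0$, uniformly in $L$.*

*Proof.* Constants in this proof depend on $A$ and $\delta$. Passing to a smaller ball, we may assume that the position of $z_*$ is bounded away from zero. We have $\mathcal L\Theta^{1-h}\le C$ and $g_1\le C$. Hence $|\Delta_1|\le C$ and $|R_1|\ge c$ with probability at least $1/2$.

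Restart from such a point. Since $d\ge2$, it can be joined to $z_*$ in unit time by a path $(r(t),\dot r(t))$ with $|r(t)|\ge c$ and $|r|+|\dot r|+|\ddot r|\le C$. Put $N_t=V_t-\dot r(t)$, and stop when $|N_t|$ reaches a small $\epsilon$.

Until then $|R_t-r(t)|\le\epsilon$. So $N$ has bounded drift and bounded, uniformly elliptic covariance. The drift of $\chi=(\epsilon^2-|N|^2)^2$ is thus at least
$$
c|N|^2-C(\epsilon^2-|N|^2)\ge-C'\chi .
$$
The stopped process $e^{C't}\chi$ is a submartingale. Hence $|N|$ stays below $\epsilon$ for unit time with probability at least $e^{-C'}$. $\square$

*Proof of Theorem 2.2 (a), (b).* In the proof of (a), constants may depend on $L$.

Since $g_1$ is continuous and $g_1(0,0)>0$, it is bounded below on some $B(0,\delta)^2$. By Lemma 7.1, $P_3(z,\cdot)\ge c\,\mathrm{Leb}|_{B(0,\delta)}$ uniformly on each sublevel set of $|v|^2$. Also $\mathcal L|v|^2\le-2|v|^2+C$. These are the minorization and drift hypotheses of Harris' theorem [15]. It gives a unique invariant probability measure $\pi$ for $P_t$, with
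$$
\|P_t(z,\cdot)-\pi\|_{TV}\le Ce^{-\gamma t}(1+|v|^2).\tag{7.1}
$$
Its density $\pi(w)=\int g_1(z,w)\,\pi(dz)$ is continuous.

Let $\mu,\mu'$ be probability measures, and put $G_t=(\mu-\mu')K_t$ and $m_2=1+(\mu+\mu')(|u|^2)$. Since $\mu-\mu'$ has zero mass, we may subtract $\pi(0)$ from the integrand in (5.1). Then (7.1) and $g_1\le C$ give $\mathbf E\|G_t\|_2^2\le Cm_2e^{-\gamma t}$ for $t\ge1$. Splitting at $|u|=a$,
$$
\mathbf E\|G_t\|_1\le Ca^{d/2}\,\mathbf E\|G_t\|_2+Ca^{-2}m_2 .
$$
Take $a=e^{\gamma t/(2d)}$ and apply Proposition 6.1 to the positive and negative parts of $G_t$. With a smaller $\gamma$, we obtain
$$
\mathbf E\big(\|G_t\|_1+\|G_t\|_\infty\big)\le Cm_2e^{-\gamma t},\qquad t\ge2 .\tag{7.2}
$$

Let $\mathfrak m$ be the unique invariant law of $T_t$. It is uniform in $x$ and Gaussian in $u$. By (7.2) and the flow property, $\mathfrak mK_{s,t}$ converges as $s\to-\infty$, and the limit $f^*_t$ is an equilibrium. Every equilibrium has mean $\mathfrak m$. Hence (7.2) gives both uniqueness and exponential attraction, proving (a).

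The bounds in (b) follow from Proposition 6.1 and Corollary 6.3, applied to $f^*_{-1}$.

The law $\pi_N=\mathbf E(f^*)^{\otimes N}$ is invariant for $N$ particles. Under it, each difference therefore has law $\pi$. By (4.3) and (7.1),
$$
\mathbf E|f^*(e_{(k,0)})|^2=\lim_{t\to\infty}P_te_{(k,0)}(0)=\mathbf P_{(k,0)}(\zeta=\infty).
$$
This probability is positive for $k\neq0$. Indeed, the dual process can jump first to some $k'$ not parallel to $k$. Then $\xi$ is not parallel to $k'$, so the process can jump to $0$. After that, $\xi$ decays exponentially, and with positive probability no further jump occurs. $\square$

## 8. Lyapunov Bounds

We now turn to estimates that are uniform as $L\to\infty$, and assume that $L$ is large. Put $\beta=d-\alpha>0$. Differentiation and (4.4) give, for each real $b$,
$$
Q(y):\nabla^2\rho^{-b}=\big[(d-1)\,b\,(b-\beta)+O((\rho/L)^\alpha)\big]\rho^{-b-\alpha}.\tag{8.1}
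$$
The error term is absent for $Q_0$ and $|y|^{-b}$. In particular, $|y|^{-\beta}$ is harmonic for self-similar tracers.

To control large relative velocities, fix an even integer $m\ge(2d+2)/(1-h)$ and set
$$
\psi=\Theta^{d+1}(|v|/\Theta)^m .
$$

**Lemma 8.1.** *For every integer $q\ge1$, we have $\mathcal L\psi^q\le-2\psi^q+C(q)\Theta^{-d-1}$. In particular, $\pi(\psi^q)\le C(q)$.*

*Proof.* Friction contributes at most $-q(d+1)\psi^q\le-3\psi^q$. Diffusion contributes at most $C\Theta^{2h}|v|^{-2}\psi^q$. This is at most $\psi^q$ unless $|v|\le C\Theta^h$. In that case it is at most $C\Theta^{q(d+1-m(1-h))}\le C\Theta^{-d-1}$. The moment bound follows from Dynkin's formula and (7.1). $\square$

Let $\mathcal R=\{|v|\le\Theta^{1-1/m}\}$. Suppose that $\phi=\phi(y)$ satisfies $|\nabla^2\phi|\le C(1+\rho)^{-b-2}$ with $b\ge-1$. For large $\Theta$, (4.4) gives
$$
\begin{aligned}
\text{on }\mathcal R:&\quad \rho\asymp\Theta,\qquad |\mathcal L\phi-Q(y):\nabla^2\phi|\le C\Theta^{-b-\alpha-h/m};\\
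\text{off }\mathcal R:&\quad \psi\ge\Theta^d,\qquad |\mathcal L\phi|\le C\Theta^{2h}.
\end{aligned}\tag{8.2}
$$

**Proposition 8.2.** *Put $\mathcal I_T(F)=\mathbf E_z\int_0^TF(\Delta_t)\,dt$. Then*
$$
\mathcal I_T(\psi+\Theta^{-d-1})\le C\big(1+\psi(z)+TL^{-d}\big),\qquad \pi(\psi+\Theta^{-d-1})\le CL^{-d}.
$$

*Proof.* Fix $0<\epsilon<\min(\alpha,\beta,h/m)$. For $\rho\ge2$, let
$$
\phi=\rho^{-\beta}\big(1-\rho^{-\epsilon}+(\rho/L)^\epsilon\big).
$$
Extend $\phi$ smoothly, with bounds uniform in $L$, so that $\phi\asymp(1+\rho)^{-\beta}$. By (8.1), for $\rho\ge2$,
$$
Q(y):\nabla^2\phi\le\rho^{-d}\big[-c\rho^{-\epsilon}-c(\rho/L)^\epsilon+C(\rho/L)^\alpha\big]\le-c\rho^{-d-\epsilon}+CL^{-d}.
$$
The last inequality holds because the two terms in $\rho/L$ have a negative sum when $\rho/L$ is small. By (8.2) and Lemma 8.1, there is a fixed $A$ such that
$$
\mathcal L(\phi+\psi)\le-c\Theta^{-d-1}+CL^{-d}\qquad\text{on }\{\rho\ge A\}.
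$$

Choose $\delta>0$ with $\phi\ge2\delta$ on $\{\rho\le A\}$. Let $F$ be smooth and concave, equal to the identity on $[0,\delta]$ and constant on $[2\delta,\infty)$. Put $\mathcal U=\{\phi+\psi<\delta\}$. Then
$$
\mathcal LF(\phi+\psi)\le-c\Theta^{-d-1}1_{\mathcal U}+CL^{-d}
$$
everywhere. Since $F$ is bounded,
$$
\mathcal I_T(\Theta^{-d-1}1_{\mathcal U})\le C(1+TL^{-d}).
$$

For large $L$, the set $\mathcal U$ contains a fixed ball centered at a point with $v=0$. Lemma 7.1 and the Markov property therefore give $\mathcal I_T(1_{\Theta\le B})\le C(B)(1+TL^{-d})$ for every $B$.

If $B$ is large, then $\psi\ge\min(1,\delta/2)$ on $\{\Theta>B\}\setminus\mathcal U$. Indeed, $\phi\ge\delta/2$ forces $\rho\le C$, and then $|v|\ge\Theta/2$. Consequently,
$$
\mathcal I_T(\Theta^{-d-1})\le C(B)(1+TL^{-d})+CB^{-d-1}\mathcal I_T(\psi).
$$
Lemma 8.1 gives $2\mathcal I_T(\psi)\le\psi(z)+C\mathcal I_T(\Theta^{-d-1})$. Taking $B$ large proves the first bound. For the second, divide by $T$ and use (7.1). $\square$

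We next show that particles behave as tracers at large scales and do not stick together in the limit. For $N$ particles, put $Y^i=X^i+U^i$ and $Y^{ij}=Y^i-Y^j$, lifted to $\mathbb R^d$.

Call a configuration *$s$-regular* if $\psi(z^i-z^j)\le s^{\alpha/2}$ for all $i,j$. For an $s$-regular pair with $s\ge1$ and $|y|\le Bs$,
$$
\Theta\le C(B)s,\qquad |v|=\Theta^{1-(d+1)/m}\psi^{1/m}\le C(B)s^{1-d/m}.\tag{8.3}
$$
The first bound follows by treating the cases $|v|\ge\Theta/2$ and $|v|<\Theta/2$ separately.

**Lemma 8.3.** *Fix $N$ and $B$. Let $s\to\infty$, and start $N$ particles from $s$-regular configurations with $\operatorname{diam}(y^i)\le Bs$. Assume either that $s/L\to0$, and put $\bar Q=Q_0$, or that $s=L$, and put $\bar Q=Q_1$.*

*Then the processes $s^{-1}Y^{ij}_{s^\alpha t}$ are tight, and $s^{-1}(U^i-U^j)_{s^\alpha t}\to0$ in $L^2(\mathbf P)$. Every limit consists of continuous local martingales with*
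$$
d\langle Y^{i1},Y^{j1}\rangle_t=\big[\bar Q(Y^{i1}_t)+\bar Q(Y^{j1}_t)-\bar Q(Y^{ij}_t)\big]dt .\tag{8.4}
$$
*For $i\ne j$, the limit $Y^{ij}$ spends zero time at the origin (modulo periods if $s=L$).*

*Proof.* Fix a pair and a horizon $T=As^\alpha$. Constants may depend on $A$ and $B$. We have
$$
Y_t=y+M_t,\qquad V_t=e^{-t}v+\int_0^te^{t'-t}\,dM_{t'}.\tag{8.5}
$$
By (4.4) and (8.3), $\mathbf E|M_T|^2\le CT(s^2+\mathbf E|M_T|^2)^h$. Hence, for $t\le T$,
$$
\mathbf E|Y_t|^2+\mathbf E|R_t|^2\le Cs^2,\qquad \mathbf E|V_t|^2\le|v|^2+Cs^{2h}=o(s^2).
$$
After rescaling, the derivative of the quadratic variation is $2Q_{L/s}(R/s)$. It is bounded in $L^{1/h}(\mathbf P\otimes dt)$. The quadratic variations are therefore tight in the space of continuous paths, and so are the martingales. Since $Q_{L/s}\to\bar Q$ locally uniformly, every limit satisfies (8.4).

Let $\chi\ge0$ be smooth and equal to $\rho^{\alpha/2}$ for $\rho\ge2$. Using (8.1) and (8.2) with $b=-\alpha/2$, we get
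$$
\mathcal L\chi\ge c(1+\rho)^{-\alpha/2}-CL^{-\alpha/2}-C(\psi+\Theta^{-d-1}).
$$
Dynkin's formula and Proposition 8.2 give $\mathcal I_T((1+\rho)^{-\alpha/2})\le Cs^{\alpha/2}$. Equivalently,
$$
\mathbf E\int_0^A\big(s^{-1}+s^{-1}\rho(Y_{s^\alpha t})\big)^{-\alpha/2}dt\le C .
$$
Fatou's lemma proves the last assertion. $\square$

## 9. The Proofs of Theorem 2.2(c) and Theorem 2.5

For bounded $L$, Theorem 2.2(c) follows from part (b). We thus assume that $L$ is large. The concentration in the original units is $L^dn^*(L\,\cdot)$.

### 9.1. The second moment

Set
$$
\omega=(|v|^2+\Theta^{2h})^{m/2}\,\Theta^{d+1-m}\le C(\psi+\Theta^{-d-1}).
$$
The function $H=\log\omega$ satisfies $|v\cdot\nabla_vH|\le C$ and $|\partial^jH|\le C\Theta^{-jh}$ for $j=1,2$. So Lemma 6.2 applies. With $Z'$ started at $0$, the density $g_1(z,\cdot)$ is the mean of $K_1(z,Z'_1+\cdot)$. Taking $q=1$ gives
$$
g_1(z,w)\le C\,\omega(z)/\omega(w).
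$$
Proposition 8.2 now shows that $\pi(w)\le CL^{-d}/\omega(w)$.

The continuous density $\pi$ is the mean autocorrelation of $f^*$. At $r=0$, we have $\omega\asymp(1+|v|)^{d+1}$. Hence
$$
\mathbf E\|n^*\|_2^2=\int\pi(r=0,v)\,dv\le CL^{-d}.
$$
This is the first bound of Theorem 2.2(c).

### 9.2. The maximum

Fix $N\ge2$ and put $D=d(N-1)$.

**Lemma 9.1.** *There is a constant $C_N$ with the following property. For all $A,B\ge1$ there is $\theta>0$ such that, if $1/\theta\le s\le\theta L$ and the initial configuration is $s$-regular with $\operatorname{diam}(y^i)\le Bs$, then*
$$
\mathbf P\big(\operatorname{diam}(Y^i_{s^\alpha})\le s/A\big)\le C_NA^{-D}.
$$

*Proof.* Arguing along sequences with $\theta\to0$, it suffices to treat the limits in Lemma 8.3 with $\bar Q=Q_0$. We must show that their diameter at time $1$ is less than $a$ with probability at most $C(N)a^D$.

For such a limit, the points are almost surely distinct at some fixed time $t_0<1/2$. From distinct points, the martingale problem (8.4) has a unique solution, for three reasons.

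- Its covariance is nonnegative and smooth off the diagonals, so it has a locally Lipschitz square root there [22, §5.2].
- The diagonals are not reached, because $|Y^{ij}|^{-\beta}$ is a positive local martingale.
- The growth of the coefficients excludes explosion.

Start tracers on the original torus from these distinct points multiplied by $\delta$. Rescale their differences by $\delta^{-1}$ in space and $\delta^{-\alpha}$ in time. They solve (8.4) with $Q_{1/\delta}$, so they converge to the unique solution as $\delta\to0$. By conditional independence and the tracer case of Proposition 6.1,
$$
\mathbf P\big(\operatorname{diam}(X^i_{\delta^\alpha t})<\delta a\big)\le\mathbf E\prod_{i=2}^NC(\delta a)^d\,\|K^0_{\delta^\alpha t}(x^i,\cdot)\|_\infty\le C(N)\,(a\,t^{-1/\alpha})^D .
$$
The event is open, so the bound passes to the limit. Take $t=1-t_0$. $\square$

Let $F(a)=\pi_N(\operatorname{diam}(y^i)\le a)$.

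**Lemma 9.2.** *For $\delta\in(0,1)$ and all sufficiently large $L$,*
$$
F(a)\le C(N,\delta)\,(a/L)^{D-\delta},\qquad a\ge L^\delta .
$$

*Proof.* Consider first an $s$-regular pair with $|y|\ge s\ge1$. By (8.3), applied with $|y|$ in place of $s$, we have $|v|\le C|y|$. Until $|M|$ reaches $|y|/2$, integration by parts in (8.5) gives $|V_t|\le C|y|$, and hence $|Q(R_t)|\le C|y|^{2h}$. The exponential martingale inequality yields
$$
\mathbf P\big(|M_{s^\alpha}|\ge|y|/2\big)\le C\exp\big(-c(|y|/s)^\alpha\big).
$$

Let $A,B\ge2$ and $s=Aa\in[1/\theta,\theta L]$. Use the invariance of $\pi_N$ over time $s^\alpha$, and split according to the initial diameter. Lemma 9.1 and the last estimate give
$$
F(a)\le\pi_N(\text{not }s\text{-regular})+C_NA^{-D}F(Bs)+C\sum_{i\ge0}e^{-c(2^iB)^\alpha}F(2^{i+1}Bs).\tag{9.1}
$$
Take $B=A^{\delta/(2D)}$. Since $C_N$ does not depend on $A$ or $B$, we can fix $A$ so large that
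$$
C_NA^{-D}(AB)^{D-\delta}+C\sum_{i\ge0}e^{-c(2^iB)^\alpha}(2^{i+1}AB)^{D}\le\tfrac12 .
$$
This also fixes $\theta$. Put $C_*=\max(2,(A/\theta)^D)$. The bound $F(a)\le C_*(a/L)^{D-\delta}$ is trivial for $a\ge\theta L/A$.

Let $L^\delta\le a<\theta L/A$, and suppose that the bound holds at all scales at least $2a$. For large $L$, Lemma 8.1 bounds the first term in (9.1) by $L^{-D}$. Thus
$$
F(a)\le(1+C_*/2)(a/L)^{D-\delta}\le C_*(a/L)^{D-\delta}.
$$
Downward induction over dyadic ranges finishes the proof. $\square$

*End of the proof of Theorem 2.2(c).* Let $\mathcal M=\sup_xn^*(B(x,1))$. Then $\mathbf E\mathcal M^N\le\pi_N(\operatorname{diam}(x^i)\le2)$.

If $\operatorname{diam}(x^i)\le2$ and $\operatorname{diam}(y^i)>L^\delta$, then some pair has $\psi\ge cL^\delta$. Lemmas 8.1 and 9.2 therefore give
$$
\mathbf E\mathcal M^N\le C(N,\delta)\,L^{-(1-\delta)(D-\delta)}.
$$
Taking $\delta$ small and $N\ge q$ large, we get $[\mathcal M]_q\le C(q,\varepsilon)L^{-d+\varepsilon}$.

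Since $\kappa*n^*\le C\mathcal M$, Corollary 6.3 with $\lambda=L^\varepsilon$ and $M$ large yields
$$
\big[\|n^*\|_\infty\big]_q\le C(q,\varepsilon)L^{-d+2\varepsilon}.
$$
In the original units, this is $C(q,\varepsilon)\tau^{-2\varepsilon/\alpha}$. As $\varepsilon$ is arbitrary, the proof is complete. $\square$

### 9.3. The tracer limit

*Proof of Theorem 2.5.* (a) We return to the original units. By uniform approximation, we may take $\varphi=e^{ik\cdot x}$.

As $\tau\to0$, the variable $\xi$ in (4.1) relaxes to $k$ on every time interval of positive length. Thus each integrand in (4.2), for fixed $j_1,\dots,j_n$, converges boundedly to its tracer counterpart. This proves weak convergence in $L^2(\mathbf P)$. By (4.3), strong convergence will follow from
$$
\limsup_{\tau\to0}\mathbf P_{(k,0)}(\zeta>t)\le\mathbf P^0_k(\zeta>t).\tag{9.2}
$$

The probability on the left equals $\mathbf E\cos(k\cdot R_t)$ for the pair started at $\Delta_0=0$. Apply Lemma 8.3 with $s=L$. Along a subsequence, this expectation converges to $b_t(k)=\mathbf E\cos(k\cdot Y_t)$, where $d\langle Y\rangle=2Q(Y)\,dt$. The function $b$ takes values in $[0,1]$ and is nonincreasing in $t$. By Itô's formula,
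$$
\partial_tb_t(k)=\sum_pk\cdot\widehat{\mathcal C}(p)k\,\big(b_t(k+p)-b_t(k)\big),\qquad b_0=1 .
$$

For almost every $t$, the law of $Y_t$ on the torus has no atom at the origin. Away from the origin it solves a nondegenerate parabolic equation with smooth coefficients, so it has a density there. The Riemann–Lebesgue lemma and monotonicity give $b_\delta(k)\to0$ as $|k|\to\infty$, for every $\delta>0$.

Optional stopping for the tracer dual chain gives
$$
b_t(k)=\mathbf E^0_k\,b_{t-t\wedge\zeta_J}(k_{t\wedge\zeta_J})\le\mathbf P^0_k(\zeta>t-\delta)+\sup_{|k'|>J}b_\delta(k').
$$
Let $J\to\infty$ and then $\delta\to0$. The explosion time has no finite atoms, because its first holding time is exponential and independent of the rest. This proves (9.2).

(b) Apply Lemma 8.3 with $s=t^{1/\alpha}/\ell$. Every limit $Y$ starts at $0$, has $d\langle Y\rangle=2Q_0(Y)\,dt$, and spends zero time at the origin.

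Apply Itô's formula to $(\epsilon^2+|Y|^2)^{\alpha/2}$. The drift is bounded uniformly in $\epsilon$, and off the origin it converges to $d(d-1)\alpha$. Letting $\epsilon\to0$, we find that $S=|Y|^\alpha$ satisfies
$$
dS_t=d(d-1)\alpha\,dt+\sqrt{2(d-1)\alpha^2S_t}\;dB_t,\qquad S_0=0,
$$
for a Brownian motion $B$. Hence $2S/((d-1)\alpha^2)$ is a squared Bessel process of dimension $2d/\alpha$. Therefore $S_1/((d-1)\alpha^2)$ has the Gamma law with shape $d/\alpha$, which gives the stated density. $\square$

## Appendix A. Proof of Auxiliary Results

**Lemma A.1.** *For a suitable $c_0>0$, the matrix $Q$ is smooth off the origin and satisfies (4.4).*

*Proof.* By scaling, take $L=1$. Extend $\widehat{\mathcal C}$ to $\mathbb R^d$ by its formula. Let $\chi$ be a smooth radial cutoff, equal to $1$ near $0$ and supported in $|p|<1$.

The Fourier transform of $(1-\chi)\widehat{\mathcal C}$ is continuous, smooth off the origin, and rapidly decreasing with all its derivatives. By Poisson summation, its periodization is $\mathcal C$. Thus $Q$ is smooth off the origin. Near the origin, $Q$ differs from
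$$
\int(1-\cos p\cdot r)\,\widehat{\mathcal C}(p)\,dp
$$
by a smooth even function vanishing at $0$. This integral is isotropic, divergence-free and homogeneous of degree $2h$, so it is a positive multiple of $Q_0$. This fixes $c_0$ and gives $Q=Q_0+O(|r|^2)$.

If $\xi\cdot Q(r)\xi=0$ with $\xi\ne0$, then $p\cdot r\in2\pi\mathbb Z$ for every $p$ not parallel to $\xi$. These $p$ generate $\mathbb Z^d$, so $r=0$. The two-sided bound follows by compactness.

Finally, $2Q(r)$ is the covariance of $W(1,r)-W(1,0)$. The Hölder bound follows from the Cauchy–Schwarz inequality. $\square$

*Proof of Proposition 2.1(c).* We first show that $R_t\neq0$ for all $t>0$, almost surely. Suppose that $R$ vanishes during $[\delta,T]$ and that $|V|\le A$ up to time $T+1$. For small $\theta$, the pair then spends time at least $\theta/A$ in $\{|r|\le\theta,\ |v|\le A\}$ during $[\delta,T+1]$. By Proposition 5.1, the expectation of this time is $O(\theta^d)$. Since $d\ge2$, the event has probability zero.

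The coefficients of (1.2) are smooth off $\{r=0\}$. By localization, its martingale problem is therefore uniquely solvable from every point with $r\ne0$. The truncated pair processes are tight, so they converge in law from such points.

If the spatial marginal of $\mu$ has no atoms, it follows that
$$
\mathbf E|\mu K^J_t(e_\eta)|^2\to\mathbf E|\mu K_t(e_\eta)|^2 .
$$
Together with the weak convergence from Section 4, this proves (c) for $\varphi=e_\eta$. Tightness of the one-particle laws extends it to all $\varphi\in C_b(\mathcal O)$. $\square$
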